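\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bdy}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Besov spaces on Poisson boundaries}
\author{Claude}
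\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract.}
The first $\ell^p$-cohomology of a hyperbolic group is known to be a Besov
space on its Gromov boundary. We obtain such a description for every finitely
generated nonamenable group. More generally, on any nonamenable network and for
any $0<p<\infty$, the boundary values of functions with finite $p$-energy are
exactly those functions on the Poisson boundary whose differences are
$p$-integrable against the Na\"im kernel. The same holds for doubling Orlicz
energies and for maps into metric spaces, with one extension operator serving
all energies. We use this to detect ends on the Poisson boundary, and to
describe the traces of Sobolev functions on every Euclidean domain satisfying
the Hardy inequality.}

\bigskip
\noindent
{\small \emph{Key words and phrases}:
Besov space, Douglas formula, extension, Hardy inequality, $\ell^p$-cohomology,
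Na\"im kernel, nonamenable group, Poisson boundary, random walk, Sobolev space,
trace.}

\medskip
\noindent
{\small Mathematics Subject Classification (2020):
Primary: 31C20; Secondary: 20F65, 31C35, 46E35, 60J50.}

\section{Introduction}

The first $\ell^p$-cohomology of a graph of bounded degree is the space of
functions with finite $p$-energy, taken modulo constants and $\ell^p$-functions.
It is a basic quasiisometry invariant of finitely generated groups, see
Gromov~\cite[Section~8]{Gr}, and it is best understood in negative curvature.
There it is a Besov space on the boundary at infinity, as shown by
Pansu~\cite{Pa} for homogeneous manifolds and by Bourdon--Pajot~\cite{BP} for
hyperbolic groups. Carrasco Piaggio~\cite{Ca} extended this to Orlicz energies,
and Boyer--Sequeira~\cite{BoSe} give a recent application. Weighted versions
are due to Bj\"orn--Bj\"orn--Gill--Shanmugalingam~\cite{BBGS} for regular trees
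and to Bj\"orn--Bj\"orn--Shanmugalingam~\cite{BBS} for hyperbolic fillings.
All these results use negative curvature in an essential way, since traces are
taken along geodesic rays and extensions are built from shadows. It is natural
to ask whether the cohomology has a description of this kind for groups which
are not hyperbolic. The aim of this paper is to answer this question
affirmatively for all nonamenable groups.

Without curvature assumptions two things were known. First, for $1<p<\infty$
every cohomology class on a nonamenable graph has a harmonic representative,
see Lohou\'e~\cite{Lo} and Gournay~\cite{Go}. Thus the bounded classes can be
viewed as functions on the Poisson boundary, but this does not tell which
functions occur. Second, for $p=2$ the answer is given by the formula of
Douglas~\cite{Dou}, which Doob~\cite{Doob} extended to Green spaces by means of
the kernel introduced by Na\"im~\cite{Na}. For Markov chains and groups see
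Silverstein~\cite{Si}, Georgakopoulos~\cite{Ge} and
Mathieu--Tokushige~\cite{MT}. That formula rests on orthogonality. Its
nonlinear version in Bogdan--Grzywny--Pietruska-Pa\l uba--Rutkowski~\cite{BGPR}
concerns Bregman type forms, and not the $p$-energy. We also mention the recent
preprints \cite{Tree1} and~\cite{Tree2} on extension from the leaves of weighted
trees, which need no isoperimetric assumption but use the tree structure.
As far as we know, for $p\ne2$ the boundary values have not been identified
for general nonamenable graphs or groups.

In the first part of the paper we show that the kernel which works for $p=2$
works for all $p$. Let $X$ be a nonamenable network with conductances $c$, let
$(\bdy X,\nu)$ be its Poisson boundary and let $\theta$ be the Na\"im kernel.
For $0<p<\infty$, every function $u$ with finite $p$-energy has a limit $\Tr u$
along the random walk, and for every measurable $f$,
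\begin{equation}\label{eq-intro}
 \inf_{\Tr u=f}\ \sum_{x,y}c(x,y)|u(x)-u(y)|^p
 \simeq\int_{\bdy X}\int_{\bdy X}|f(\xi)-f(\eta)|^p\,
 \theta(\xi,\eta)\,d\nu(\xi)\,d\nu(\eta).
\end{equation}
The comparison constants depend only on $p$ and on the spectral radius of $X$.
Moreover, the kernel of $\Tr$ is exactly $\ell^p$. Hence, for every finitely
generated nonamenable group $G$ and $1\le p<\infty$,
\[
 \ell^pH^1(G)\cong B_p(\bdy G)/\R ,
\]
where $B_p$ is the Besov space defined by the right-hand side
of~\eqref{eq-intro}, see Theorems~\ref{thm-main} and~\ref{thm-cohom}.
We prove this with $t^p$ replaced by an arbitrary doubling function, and for
maps into arbitrary complete separable metric spaces. No bound on the degrees or
the conductances is needed in~\eqref{eq-intro}. For $p\ge1$, the double integral
is also given by an exact limit formula, see Theorem~\ref{thm-limit}.
Nonamenability cannot be dropped (Example~\ref{ex-amen}), and we make no claim
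about amenable groups.

The proofs replace geodesics by two-sided random walk trajectories. The natural
measure on such trajectories goes back to Hunt~\cite{Hu}, and is the intensity
of the random interlacements of Sznitman~\cite{Sz} and Teixeira~\cite{Te}.
Combining the moment formula of Kac~\cite{Kac} with the spectral gap, we see
that a typical trajectory which meets a set of edges does so only a few times,
whatever the set is. This gives the trace estimate. For the extension we use
medians with respect to harmonic measure, and the second moment method then
compares distribution functions directly. Medians have earlier replaced averages
in Whitney extensions, see Heikkinen--Ihnatsyeva--Tuominen~\cite{HIT}.

The second part of the paper contains applications. In
Section~\ref{sect-groups} we show that the Besov spaces on the Poisson boundary
are invariant under quasiisometries, and that the ends of a graph can be
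recognized from the boundary sets of finite perimeter. In
Section~\ref{sect-domains} we turn to Sobolev functions on a domain
$\Om\subset\R^N$. Their traces were described by Gagliardo~\cite{Ga} for
Lipschitz domains, by Jonsson--Wallin~\cite{JW} for Ahlfors regular boundaries,
and by Shvartsman~\cite{Sh} for arbitrary domains when $p>N$. We obtain a
description by a double integral for all $p\ge1$ on every domain satisfying the
$p$-Hardy inequality, see Theorem~\ref{thm-domain}. For $p>1$ this covers all
simply connected planar domains. The price of this generality is that the kernel
is expressed through a Green function rather than a distance.

\section{Notation and preliminaries}

A \emph{network} is a countably infinite set $X$ together with a symmetric
function $c:X\times X\to[0,\infty)$ such that
\[
 0<m(x):=\sum_{y\in X}c(x,y)<\infty\quad\text{for all }x\in X,
\]
and such that the graph with edge set $E=\{(x,y):c(x,y)>0\}$ is connected.
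Edges are thus oriented, and we regard $c$ and $m$ as measures on $E$ and $X$.
A locally finite connected graph is viewed as a network with $c=1$ on its edges.

The \emph{random walk} on $X$ has transition probabilities $P(x,y)=c(x,y)/m(x)$.
Its law on $X^\N$, when started at $x$, is denoted by $\PP_x$. The operator $P$
is self-adjoint on $\ell^2(m)$, and its norm $\rho$ is the \emph{spectral
radius}. The network is \emph{nonamenable} if $\rho<1$, and we then put
\[
 \La=\frac1{1-\rho}.
\]
By Cheeger's inequality, see Lyons--Peres~\cite[Theorem~6.7]{LP}, we have
$\rho<1$ if and only if there is a constant $C$ such that
\begin{equation}\label{eq-cheeger}
 m(A)\le C\,c\bigl(A\times(X\setminus A)\bigr)
 \quad\text{for all finite }A\subset X.
\end{equation}
By Kesten~\cite{Ke}, a Cayley graph is nonamenable exactly when the group is.
The \emph{Green function}
\[
 g(x,y)=\frac1{m(y)}\sum_{n=0}^\infty P^n(x,y)
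\]
is symmetric, and $X$ is \emph{transient} if $g$ is finite. Nonamenable networks
are transient, since $P^n(x,x)\le\rho^n$.

Two sequences in $X^\N$ are equivalent if they agree after finitely many initial
terms have been removed from each. The \emph{Poisson boundary} $\bdy X$ is the
set of equivalence classes, a subset of $\bdy X$ being measurable if its
preimage in $X^\N$ is Borel. The class of $\om$ is denoted by $\om_\infty$, and
the \emph{harmonic measure} $\nu_x$ is the law of $\om_\infty$ under $\PP_x$.
Since $\nu_x=\sum_yP(x,y)\nu_y$, these measures have the same null sets. We fix
$o\in X$, and write $\nu=\nu_o$ and $k(x,\cdot)=d\nu_x/d\nu$. Functions on
$\bdy X$ which agree $\nu$-a.e.\ are identified. The Markov property and
L\'evy's zero-one law show that for measurable $A\subset\bdy X$,
\begin{equation}\label{eq-levy}
 \nu_{\om_n}(A)\to\one_A(\om_\infty)\quad\PP_x\text{-a.s., as }n\to\infty .
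\end{equation}

A \emph{gauge} is an increasing homeomorphism $\Phi$ of $[0,\infty)$ satisfying
$\Phi(2t)\le C_\Phi\Phi(t)$ for some constant $C_\Phi$. The main example is
$\Phi(t)=t^p$ with $0<p<\infty$. We set $\Phi(\infty)=\infty$, and shall often use
the inequality $\Phi(s+t)\le C_\Phi(\Phi(s)+\Phi(t))$ and the identity
\begin{equation}\label{eq-cake}
 \int\Phi(F)\,d\mu=\int_0^\infty\mu(F>s)\,d\Phi(s),
\end{equation}
valid for any measure $\mu$ and any measurable $F\ge0$.

Throughout, $\Phi$ is a gauge and $(Y,d)$ is a complete separable metric space.
For $u:X\to Y$ let $|du|(x,y)=d(u(x),u(y))$ and
\[
 \E_\Phi(u)=\sum_{e\in E}c(e)\,\Phi(|du|(e)).
\]
The maps with $\E_\Phi(u)<\infty$ form the space $D_\Phi(X;Y)$. We omit $Y$ when
$Y=\R$, and replace the index $\Phi$ by $p$ when $\Phi(t)=t^p$.

The notation $a\lesssim b$ means that $a\le Cb$, and $a\simeq b$ means that
$a\lesssim b\lesssim a$. Unless otherwise stated, $C$ depends only on $\rho$ and
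$\Phi$.

\section{The Na\"im kernel and Besov functions on $\bdy X$}

\emph{In this section $X$ is a transient network.}

\medskip

Let $\PP$ be the $\sigma$-finite measure on $W=X^\Z$ determined by
\[
 \PP(\om_j=x_j\text{ for }a\le j\le b)=m(x_a)\prod_{j=a}^{b-1}P(x_j,x_{j+1}).
\]
It is invariant under the shift $\sigma$. For $\om\in W$ we write
$e_j=(\om_j,\om_{j+1})$, and let $\om_\infty$ and $\om_{-\infty}$ be the classes
of $(\om_0,\om_1,\ldots)$ and $(\om_0,\om_{-1},\ldots)$. Both are unchanged by
the shift. By the symmetry of $c$, the two halves of $\om$ are, given $\om_0=x$,
independent random walks started at $x$. Similarly,
\begin{equation}\label{eq-indep}
 \PP\bigl(e_0=(x,y),\ \om_{-\infty}\in A,\ \om_\infty\in B\bigr)
 =c(x,y)\,\nu_x(A)\,\nu_y(B).
\end{equation}

We want to count each trajectory once, regardless of its parametrization.
By transience, $\PP$-a.e.\ $\om$ visits each vertex only finitely many times.
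Enumerate $X$, and let $W_0$ consist of those $\om$ with this property for which
$\om_0$ has the smallest number among the visited vertices and $\om_j\ne\om_0$
for $j<0$. The sets $\sigma^jW_0$, $j\in\Z$, partition $W$ up to a null set.
Hence the restriction $\QQ$ of $\PP$ to $W_0$ satisfies
\begin{equation}\label{eq-unfold}
 \int\sum_{j\in\Z}\psi(\sigma^j\om)\,d\QQ(\om)=\int\psi\,d\PP
\end{equation}
for all measurable $\psi\ge0$. It follows that the $\QQ$-measure of a
shift-invariant set does not depend on the enumeration, and that such a set is
$\QQ$-null if and only if it is $\PP$-null.

Let $\Theta$ be the image of $\QQ$ under $\om\mapsto(\om_{-\infty},\om_\infty)$.
For a finite nonempty set $K\subset X$, let $\Theta_K$ be the image of the
restriction of $\QQ$ to the trajectories which visit $K$. The following lemma
expresses these measures in terms of the Green function.

\begin{lem}\label{lem-kernel}
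The matrix $g_K=(g(x,y))_{x,y\in K}$ is invertible, and $\Theta_K$ has the density
\[
 \theta_K(\xi,\eta)=\sum_{x,y\in K}g_K^{-1}(x,y)\,k(x,\xi)\,k(y,\eta)
\]
with respect to $\nu\otimes\nu$. As $K$ increases to $X$, these densities
increase a.e.\ to a symmetric function $\theta$ with values in $(0,\infty]$, and
$d\Theta=\theta\,d(\nu\otimes\nu)$.
\end{lem}

\begin{proof}
For $0<t<1$ we have $\sum_nt^nP^n=(I-tP)^{-1}\ge\frac12I$ on $\ell^2(m)$.
Letting $t\to1$ shows that $g_K$ is positive definite. For $y\in K$ put
\[
 \nu_y^K(A)=\PP_y(\om_\infty\in A\text{ and }\om_j\notin K\text{ for all }j\ge1).
\]
Applying \eqref{eq-unfold} to the trajectories whose first visit to $K$ takes
place at time $0$, we get
\[
 \Theta_K=\sum_{y\in K}m(y)\,\nu_y^K\otimes\nu_y .
\]
Decomposing the walk from $x\in K$ according to its last visit to $K$ gives
$\nu_x=\sum_{y\in K}g(x,y)m(y)\nu_y^K$. Thus
$m(y)\nu_y^K=\sum_{x\in K}g_K^{-1}(x,y)\nu_x$, which proves the formula for
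$\theta_K$. The measures $\Theta_K$ increase to $\Theta$, and
$\theta_{\{o\}}=1/g(o,o)>0$, so the last statement follows.
\end{proof}

If $k(\cdot,\xi)$ and $k(\cdot,\eta)$ are replaced by $g(\cdot,a)/g(o,a)$ and
$g(\cdot,b)/g(o,b)$ with $a,b\in K$, then the sum defining $\theta_K$ equals
$g(a,b)/(g(o,a)g(o,b))$. This is the quotient studied in Na\"im~\cite{Na}, and
we call $\theta$ the \emph{Na\"im kernel}. See also Corollary~\ref{cor-doob}.

\begin{deff}
The \emph{Besov space} $B_\Phi(\bdy X;Y)$ consists of all measurable maps
$f:\bdy X\to Y$ for which
\[
 \B_\Phi(f):=\int_{\bdy X}\int_{\bdy X}\Phi\bigl(d(f(\xi),f(\eta))\bigr)\,
 \theta(\xi,\eta)\,d\nu(\xi)\,d\nu(\eta)<\infty ,
\]
with the convention $0\cdot\infty=0$.
\end{deff}

The next example explains the name.

\begin{example}\label{ex-tree}
Let $X$ be a tree rooted at $o$, in which each vertex has $b\ge2$ children. Give
the edges between levels $n$ and $n+1$ the conductance $a^n$, and assume that
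$\lambda:=ab>1$. In this example the comparison constants depend on $a$ and $b$.
At each vertex $x$ the conductance to the children exceeds that to the parent by
an amount comparable to $m(x)$. Summing over $x\in A$ gives \eqref{eq-cheeger},
so $X$ is nonamenable. Its Poisson boundary is the space of ends with the
uniform measure.

Suppose that the last common ancestor $z$ of $\xi$ and $\eta$ has level $n$.
Every trajectory from $\xi$ to $\eta$ visits $z$, and
$k(z,\xi)=k(z,\eta)=g(z,z)/g(o,z)$. We have $g(z,z)\simeq1/m(z)\simeq a^{-n}$ and
$g(o,z)=\sum_{j\ge n}b^{-j-1}a^{-j}\simeq\lambda^{-n}$. Hence
\[
 \theta(\xi,\eta)=\theta_{\{z\}}(\xi,\eta)=\frac{g(z,z)}{g(o,z)^2}
 \simeq(b\lambda)^n .
\]
In the visual metric $d_\eps(\xi,\eta)=e^{-\eps n}$ the boundary has dimension
$Q=(\log b)/\eps$. Writing $\lambda=e^{\eps sp}$, we obtain
$\theta\simeq d_\eps^{-Q-sp}$, and so $B_p(\bdy X)$ is the usual Besov space
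$B^s_{p,p}$. For $a=e^{\eps p-\beta}$ we get $s=1-(\beta-\log b)/p\eps$, which is
the exponent in the trace theorem of
Bj\"orn--Bj\"orn--Gill--Shanmugalingam~\cite[Theorem~6.5]{BBGS}.
\end{example}

\section{Occupation estimates on nonamenable networks}

\emph{From here to the end of Section~\ref{sect-groups}, the network $X$ is
nonamenable, except in Example~\ref{ex-amen}.}

\medskip

For $A\subset E$, let $N_A(\om)$ be the number of $j\in\Z$ such that $e_j\in A$.
The spectral gap enters the proof of the trace theorem only through the
following lemma.

\begin{lem}\label{lem-kac}
For every $A\subset E$ and every $s\ge0$,
\[
 \int N_A^2\,d\QQ\le3\La\,c(A)\quad\text{and}\quad
 \QQ(N_A>s)\le3e^{-s/3\La}\,c(A).
\]
\end{lem}

\begin{proof}
We may assume that $c(A)<\infty$. For $\varphi:E\to[0,\infty)$ let
\[
 \bar\varphi(x)=\sum_yP(x,y)\varphi(x,y)\quad\text{and}\quad
 R\varphi(x,y)=\sum_{j=0}^\infty P^j\bar\varphi(y).
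\]
Thus $R\varphi(e)$ is the conditional expectation of $\sum_{j\ge1}\varphi(e_j)$
given $e_0=e$. Since $\sum_xc(x,y)=m(y)$, Jensen's inequality gives
\[
 \|R\varphi\|_{\ell^2(c)}=\Bigl\|\sum_{j=0}^\infty P^j\bar\varphi\Bigr\|_{\ell^2(m)}
 \le\La\|\bar\varphi\|_{\ell^2(m)}\le\La\|\varphi\|_{\ell^2(c)}.
\]
Put $R_A\varphi=\one_AR\varphi$. The binomial coefficient $\binom{N_A}{r}$,
$r\ge1$, counts the increasing $r$-tuples of times at which $\om$ uses $A$.
We move the first of these times to $0$ by \eqref{eq-unfold}, and apply the
Markov property at each of them. This yields
\begin{equation}\label{eq-binom}
 \int\binom{N_A}{r}\,d\QQ=\langle\one_A,R_A^{r-1}\one_A\rangle_{\ell^2(c)}
 \le\La^{r-1}c(A).
\end{equation}
As $N^2=N+2\binom N2$ and $\La\ge1$, the first estimate follows.

Next let $t=1/2\La$. Summing \eqref{eq-binom} we obtain
\[
 \int\bigl((1+t)^{N_A}-1\bigr)\,d\QQ\le\sum_{r=1}^\infty t^r\La^{r-1}c(A)=2t\,c(A).
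\]
If $N_A>s$, then $N_A\ge1$ and the integrand is at least
$t(1+t)^{N_A-1}\ge t(1+t)^{s-1}$. Since $1+t\le\frac32$ and
$\log(1+t)\ge\frac23t$, this proves the second estimate.
\end{proof}

The first estimate says that the same trajectories cannot be responsible for
much of the traffic through many different edges. We use it in the following
form.

\begin{lem}\label{lem-cover}
Let $F\subset W$ be measurable and shift-invariant, and let $A\subset E$ and
$\delta>0$. If\/ $\PP(F\cap\{e_0=e\})\ge\delta c(e)$ for all $e\in A$, then
\[
 c(A)\le\frac{3\La}{\delta^2}\,\QQ(F).
\]
\end{lem}

\begin{proof}
It suffices to consider finite $A$. By \eqref{eq-unfold}, the Cauchy--Schwarz
inequality and Lemma~\ref{lem-kac},
\[
 \delta c(A)\le\PP(F\cap\{e_0\in A\})=\int_FN_A\,d\QQ
 \le\bigl(3\La\,c(A)\,\QQ(F)\bigr)^{1/2}.\qedhere
\]
\end{proof}

The second estimate in Lemma~\ref{lem-kac} controls sums along trajectories.

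\begin{lem}\label{lem-var}
Let $\varphi:E\to[0,\infty)$ and $V_\varphi=\sum_{j\in\Z}\varphi(e_j)$. Then
\[
 \int\Phi(V_\varphi)\,d\QQ\lesssim\sum_{e\in E}c(e)\,\Phi(\varphi(e)).
\]
\end{lem}

\begin{proof}
Fix $s>0$ and let $A_n=\{e:\varphi(e)>2^{-n}s\}$, $n\ge0$. If $N_{A_n}\le n^2$
for all $n\ge0$, then $\om$ does not use $A_0$, and
\[
 V_\varphi\le\sum_{n=1}^\infty2^{1-n}s\,n^2=12s .
\]
Lemma~\ref{lem-kac} therefore implies that
\[
 \QQ(V_\varphi>12s)\le3\sum_{n=0}^\infty e^{-n^2/3\La}\,c(2^n\varphi>s).
\]
Integrating with respect to $d\Phi(s)$, and using \eqref{eq-cake} together with
$\Phi(2^nt)\le C_\Phi^n\Phi(t)$, we get
\[
 \int\Phi(V_\varphi/12)\,d\QQ
 \le3\sum_{n=0}^\infty e^{-n^2/3\La}C_\Phi^n\sum_{e\in E}c(e)\,\Phi(\varphi(e)).
\]
The series in $n$ converges, and
$\Phi(V_\varphi)\le C_\Phi^4\Phi(V_\varphi/12)$.
\end{proof}

\section{Traces of finite energy maps on nonamenable networks}

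We first construct the trace and the extension, and then determine when two maps
have the same trace. The three results are collected in Theorem~\ref{thm-main}.

\begin{prop}\label{prop-trace}
For every $u\in D_\Phi(X;Y)$ there is a measurable map $\Tr u:\bdy X\to Y$ such
that for all $x\in X$,
\[
 u(\om_n)\to\Tr u(\om_\infty)\quad\PP_x\text{-a.s., as }n\to\infty .
\]
Moreover, $\B_\Phi(\Tr u)\lesssim\E_\Phi(u)$.
\end{prop}

For real-valued $u$ and $\Phi(t)=t^2$ the limit exists on every transient
network, see Ancona--Lyons--Peres~\cite{ALP}. The following example shows that
transience is not enough in general.

\begin{example}\label{ex-amen}
Let $X$ consist of two copies of $\Z^3$ joined by one edge. Then $\bdy X$ has
two atoms, which carry all the measure. Every trajectory from one to the other
uses the joining edge, so $B_p(\bdy X)$ is two-dimensional for all $p$,
by~\eqref{eq-unfold}. However, $u(x)=\sin\log(1+|x|)$ belongs to $D_p(X)$ when
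$p>3$, and has no limit along any path tending to infinity.
\end{example}

\begin{proof}[Proof of Proposition~\ref{prop-trace}]
Let $V=V_{|du|}$. By Lemma~\ref{lem-var}, $V<\infty$ holds $\QQ$-a.e., and hence
$\PP$-a.e. As $Y$ is complete, $u(\om_n)$ converges $\PP_x$-a.s.\ for every $x$.
Both the existence and the value of the limit depend only on $\om_\infty$, so the
limit defines a measurable map $\Tr u$ a.e.\ on $\bdy X$. For $\QQ$-a.e.\ $\om$,
\[
 d\bigl(\Tr u(\om_{-\infty}),\Tr u(\om_\infty)\bigr)\le V(\om).
\]
Lemmas~\ref{lem-kernel} and~\ref{lem-var} now give
$\B_\Phi(\Tr u)\le\int\Phi(V)\,d\QQ\lesssim\E_\Phi(u)$.
\end{proof}

We turn to the extension. Let $f:\bdy X\to Y$ be measurable. For $x\in X$ put
\[
 r(x)=\inf\bigl\{r>0:\nu_x(d(f,a)\le r)\ge\tfrac34\text{ for some }a\in Y\bigr\}
 <\infty ,
\]
and choose a point $\Ext f(x)\in Y$ such that
\begin{equation}\label{eq-median}
 \nu_x\bigl(d(f,\Ext f(x))\le2r(x)\bigr)\ge\tfrac34 .
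\end{equation}
This is clearly possible if $r(x)>0$. If $r(x)=0$, take $a_j$ with
$\nu_x(d(f,a_j)\le1/j)\ge\frac34$. Any two of these sets intersect, so
$d(a_i,a_j)\le1/i+1/j$, and the limit of the sequence $a_j$
satisfies~\eqref{eq-median}. Note that the construction does not involve $\Phi$.

\begin{prop}\label{prop-ext}
Let $f:\bdy X\to Y$ be measurable and $u=\Ext f$. Then $u(\om_n)\to f(\om_\infty)$
holds $\PP_x$-a.s.\ for every $x\in X$, and for all $s>0$,
\begin{equation}\label{eq-distr}
 c(|du|>5s)\le48\La\,\Theta\bigl(\{(\xi,\eta):d(f(\xi),f(\eta))>s\}\bigr).
\end{equation}
In particular, $\E_\Phi(u)\le48\La C_\Phi^3\,\B_\Phi(f)$ for every gauge $\Phi$.
\end{prop}

\begin{proof}
Almost surely, \eqref{eq-levy} holds for all the sets $\{d(f,a)\le t\}$, where
$t>0$ is rational and $a$ belongs to a fixed countable dense subset of $Y$.
Consider such a path $\om$. Given $t$, choose $a$ with
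$d(f(\om_\infty),a)\le t$. For large $n$ we then have
$\nu_{\om_n}(d(f,a)\le t)\ge\frac34$. Thus $r(\om_n)\le t$, and this set
intersects the set in \eqref{eq-median} with $x=\om_n$. It follows that
$d(u(\om_n),a)\le3t$, and so $d(u(\om_n),f(\om_\infty))\le4t$. This proves the
convergence.

To prove \eqref{eq-distr}, let $(x,y)\in E$ satisfy $d(u(x),u(y))>5s$. We claim
that
\begin{equation}\label{eq-claim}
 (\nu_x\otimes\nu_y)\bigl(\{(\xi,\eta):d(f(\xi),f(\eta))>s\}\bigr)\ge\tfrac14 .
\end{equation}

\medskip
\emph{Case} 1. \emph{$r(x)>s$ or $r(y)>s$.} By symmetry we may assume that
$r(x)>s$. Then $\nu_x(d(f,a)>s)>\frac14$ for every $a\in Y$. Taking $a=f(\eta)$
and integrating with respect to $\nu_y$ gives~\eqref{eq-claim}.

\medskip
\emph{Case} 2. \emph{$r(x)\le s$ and $r(y)\le s$.} By \eqref{eq-median}, the
inequalities $d(f(\xi),u(x))\le2s$ and $d(f(\eta),u(y))\le2s$ both hold on a set
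of $\nu_x\otimes\nu_y$-measure at least $\frac9{16}$. On that set,
$d(f(\xi),f(\eta))>s$. Thus \eqref{eq-claim} holds again.

\medskip
In view of \eqref{eq-indep} and \eqref{eq-claim}, Lemma~\ref{lem-cover} applies
with $\delta=\frac14$,
\[
 A=\{|du|>5s\}\quad\text{and}\quad
 F=\{\om:d(f(\om_{-\infty}),f(\om_\infty))>s\}.
\]
This gives \eqref{eq-distr}. The last statement follows from \eqref{eq-cake},
since $\Phi(t)\le C_\Phi^3\Phi(t/5)$.
\end{proof}

\begin{prop}\label{prop-kernel}
Let $u,v\in D_\Phi(X;Y)$ and $w(x)=d(u(x),v(x))$. Then $\Tr u=\Tr v$ if and only
if $\sum_xm(x)\Phi(w(x))<\infty$. In that case,
\begin{equation}\label{eq-hardy}
 \sum_{x\in X}m(x)\,\Phi(w(x))\lesssim\E_\Phi(u)+\E_\Phi(v).
\end{equation}
\end{prop}

For $u=\one_A$ with $A$ finite and $v=0$, inequality \eqref{eq-hardy} reduces to
\eqref{eq-cheeger}. It is therefore equivalent to nonamenability.

\begin{proof}
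By \eqref{eq-unfold}, the sum in \eqref{eq-hardy} equals
$\int\sum_j\Phi(w(\om_j))\,d\QQ$. If it is finite, then $w(\om_n)\to0$ a.e., and
so $\Tr u=\Tr v$.

Conversely, assume that the traces agree, and let $\varphi=|du|+|dv|$. Since
$|dw|\le\varphi$ and $w(\om_n)\to0$, we have $w(\om_0)\le V_\varphi(\om)$ for
$\PP$-a.e.\ $\om$. Lemma~\ref{lem-cover} with $\delta=1$, $F=\{V_\varphi>s\}$ and
$A=\{(x,y)\in E:w(x)>s\}$ yields
\[
 m(w>s)\le3\La\,\QQ(V_\varphi>s).
\]
Now \eqref{eq-hardy} follows from \eqref{eq-cake} and Lemma~\ref{lem-var}.
\end{proof}

Together, Propositions~\ref{prop-trace}, \ref{prop-ext} and~\ref{prop-kernel}
prove our main result.

\begin{thm}\label{thm-main}
Let $X$ be a nonamenable network, $\Phi$ be a gauge and $Y$ be a complete
separable metric space. Then $\Tr$ maps $D_\Phi(X;Y)$ onto $B_\Phi(\bdy X;Y)$, and
\[
 \inf\{\E_\Phi(u):u\in D_\Phi(X;Y)\text{ and }\Tr u=f\}\simeq\B_\Phi(f),
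\]
with constants depending only on $\rho$ and $C_\Phi$. Two maps
$u,v\in D_\Phi(X;Y)$ have the same trace if and only if
$\sum_xm(x)\Phi(d(u(x),v(x)))<\infty$.
\end{thm}

For real-valued functions and $p>1$ the extension can be taken linear.

\begin{prop}\label{prop-linear}
Let $1<p<\infty$ and $f\in B_p(\bdy X)$. Then the Poisson integral
$Hf(x)=\int f\,d\nu_x$ exists, $\Tr Hf=f$ and $\E_p(Hf)\simeq\B_p(f)$.
\end{prop}

This fails for $p=1$, which is why medians were needed above. Indeed, take $a=1$
in Example~\ref{ex-tree}, and let $f\in B_1(\bdy X)$ be the characteristic
function of the ends below one child of the root. Below the other children,
$|dHf|$ is comparable to $b^{-n}$ on level $n$, and hence $\E_1(Hf)=\infty$.

\begin{proof}[Proof of Proposition~\ref{prop-linear}]
The operator $P$ is a contraction on $\ell^1(m)$ and $\ell^\infty(m)$. By the
Riesz--Thorin theorem its norm on $\ell^p(m)$ is at most
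$\rho^{2\min\{1/p,1-1/p\}}<1$. Let $u=\Ext f$ and
$\psi(x)=\sum_yP(x,y)|u(x)-u(y)|$. Jensen's inequality gives
$\|\psi\|^p_{\ell^p(m)}\le\E_p(u)$, and $|u-Pu|\le\psi$. Hence
\[
 w:=\sum_{j=0}^\infty P^j(u-Pu)\quad\text{satisfies}\quad
 \E_p(w)\le2^p\|w\|^p_{\ell^p(m)}\lesssim\E_p(u).
\]
The $\PP_x$-expectation of $\sum_{j\ge0}|du|(e_j)$ is
$\sum_jP^j\psi(x)<\infty$. By dominated convergence, $f\in L^1(\nu_x)$ and
\[
 Hf(x)=\lim_{n\to\infty}P^nu(x)=u(x)-w(x).
\]
The conclusion now follows from Propositions~\ref{prop-trace},
\ref{prop-ext} and~\ref{prop-kernel}.
\end{proof}

As a consequence we can solve the Dirichlet problem at infinity for the
$p$-Laplacian. Recall that $u\in D_p(X)$ is \emph{$p$-harmonic} if for all $x$,
\[
 \sum_yc(x,y)|u(y)-u(x)|^{p-2}(u(y)-u(x))=0 .
\]

\begin{cor}
Let $1<p<\infty$. A function $f$ on $\bdy X$ is the trace of a $p$-harmonic
function $u\in D_p(X)$ if and only if $f\in B_p(\bdy X)$. The function $u$ is
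then unique, and $\E_p(u)\simeq\B_p(f)$.
\end{cor}

\begin{proof}
Necessity is contained in Proposition~\ref{prop-trace}. If $f\in B_p(\bdy X)$,
then the functions in $D_p(X)$ with trace $f$ form the affine space
$Hf+\ell^p(m)$. On this space $\E_p$ is continuous and strictly convex, and it is
coercive by \eqref{eq-hardy}. It therefore has a unique minimizer, which is its
only critical point. Since finitely supported functions are dense in
$\ell^p(m)$, the critical points are exactly the $p$-harmonic functions in this
space. The estimate follows from Theorem~\ref{thm-main}.
\end{proof}

\section{A limit formula for the Besov energy}

Theorem~\ref{thm-main} determines $\B_\Phi(\Tr u)$ up to multiplicative
constants. Its exact value can be computed inside $X$, from any extension, by
taking differences over many steps of the walk.

\begin{thm}\label{thm-limit}
Let $\Phi$ be a convex gauge and $u\in D_\Phi(X;Y)$. Then
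\[
 \B_\Phi(\Tr u)=\lim_{n\to\infty}\frac1n\sum_{x,y\in X}m(x)P^n(x,y)\,
 \Phi\bigl(d(u(x),u(y))\bigr).
\]
\end{thm}

\begin{proof}
By \eqref{eq-unfold}, the $n$th term on the right equals $\int S_n\,d\QQ$, where
\[
 S_n(\om)=\frac1n\sum_{j\in\Z}\Phi\bigl(d(u(\om_j),u(\om_{j+n}))\bigr).
\]
Let $V=V_{|du|}$, and split this sum according to the residue of $j$ modulo $n$.
Within one residue class the intervals $[j,j+n)$ are disjoint. A convex gauge is
superadditive, so the sum over each class is at most $\Phi(V)$. Thus
$S_n\le\Phi(V)$, which is $\QQ$-integrable by Lemma~\ref{lem-var}.

Fix $\om$ with $V(\om)<\infty$, and let
$D=d(\Tr u(\om_{-\infty}),\Tr u(\om_\infty))$. Given $\eps>0$, choose an integer
$L\ge1$ such that the sum of $|du|(e_j)$ over $j\notin[-L,L)$ is at most $\eps$.
For $n>2L$, exactly $n-2L+1$ residue classes contain a number $j$ with $j\le-L$
and $j+n\ge L$. For such $j$ the distance $d(u(\om_j),u(\om_{j+n}))$ differs from
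$D$ by at most $\eps$, and the remaining terms in its class add up to at most
$\Phi(\eps)$. Each of the other $2L-1$ classes contributes at most $\Phi(V)$.
Hence
\[
 \Phi(\max\{D-\eps,0\})\le\liminf_{n\to\infty}S_n\le\limsup_{n\to\infty}S_n
 \le\Phi(D+\eps)+\Phi(\eps).
\]
Letting $\eps\to0$ shows that $S_n\to\Phi(D)$, and dominated convergence
completes the proof.
\end{proof}

For $p=2$ we recover, in our setting, the formula of Douglas and Doob.

\begin{cor}\label{cor-doob}
If $f\in B_2(\bdy X)$, then $\E_2(Hf)=\B_2(f)$.
\end{cor}

\begin{proof}
Since $Hf(\om_n)$ is a martingale, its increments are orthogonal. Hence, for
$u=Hf$ and $\Phi(t)=t^2$, every term of the sequence in Theorem~\ref{thm-limit}
equals $\E_2(Hf)$.
\end{proof}

\section{Cohomology, quasiisometries and ends}\label{sect-groups}

\emph{In this section all networks are nonamenable graphs of bounded degree.}

\medskip

For $1\le p<\infty$, the first $\ell^p$-cohomology of $X$ is
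\[
 \ell^pH^1(X)=D_p(X)/(\ell^p(X)+\R),
\]
with the quotient norm induced by $\E_p^{1/p}$. When $X$ is a Cayley graph of a
group $G$, this is $H^1(G,\ell^p(G))$. In that case $G$ preserves $\PP$, and
hence also $\Theta$.

\begin{thm}\label{thm-cohom}
For $1\le p<\infty$, the trace induces an isomorphism of normed spaces
\[
 \ell^pH^1(X)\longrightarrow B_p(\bdy X)/\R ,
\]
which commutes with the automorphisms of $X$. In particular, this holds for every
Cayley graph of every finitely generated nonamenable group.
\end{thm}

\begin{proof}
The trace is linear, commutes with automorphisms and preserves constants.
By Theorem~\ref{thm-main} it is onto, its kernel is $\ell^p(X)$, and the quotient
norm is comparable to $\B_p^{1/p}$.
\end{proof}

A quasiisometry need not respect harmonic measures. It nevertheless acts on the
Besov spaces, because it acts on maps of finite energy. The latter fact is
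standard, cf.\ Holopainen--Soardi~\cite{HS}.

\begin{prop}
Let $F:X\to X'$ be a quasiisometry. Then
\[
 F_\#(\Tr u)=\Tr(u\circ F),\quad u\in D_\Phi(X';Y),
\]
defines a bijection $F_\#:B_\Phi(\bdy X';Y)\to B_\Phi(\bdy X;Y)$. It satisfies
$\B_\Phi(F_\#f)\simeq\B_\Phi(f)$, with constants depending on $X$, $X'$, $F$ and
$\Phi$, and it commutes with postcomposition by Lipschitz maps.
\end{prop}

Taking $Y=\R^2$, we see that $F_\#$ preserves sums, maxima and products of
bounded real-valued functions. This applies in particular to two Cayley graphs of
the same group.

\begin{proof}
Let $F'$ be a coarse inverse of $F$. The images of two neighbors in $X$ can be
joined by a path of bounded length, and each edge of $X'$ lies on boundedly many
of these paths. As $\Phi$ is doubling, $\E_\Phi(u\circ F)\lesssim\E_\Phi(u)$.
In the same way,
\[
 \sum_{x\in X'}\Phi\bigl(d(u(x),u(F(F'(x))))\bigr)\lesssim\E_\Phi(u).
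\]
Since $F$ is boundedly many-to-one, the finiteness of $\sum\Phi(d(u,v))$ implies
that of $\sum\Phi(d(u\circ F,v\circ F))$. The same statements hold with the roles
of $F$ and $F'$ interchanged. By Theorem~\ref{thm-main}, $F_\#$ is therefore well
defined, has the inverse $F'_\#$, and satisfies the stated estimate. Finally,
$\Tr(\psi\circ u)=\psi\circ\Tr u$ when $\psi$ is Lipschitz.
\end{proof}

We next apply Theorem~\ref{thm-main} with $Y=\{0,1\}$. For measurable
$A\subset\bdy X$, call $\Theta(A\times(\bdy X\setminus A))$ the \emph{perimeter}
of $A$. The theorem shows that it is comparable to the least number of edges
leaving a set $U\subset X$ with $\Tr\one_U=\one_A$. In particular, $A$ has finite
perimeter if and only if it is cut out by finitely many edges.

\begin{cor}
The following are equivalent for each $0<p\le1$\/\textup{:}
\begin{enumerate}
\item[\textup{(a)}] $X$ has more than one end\/\textup{;}
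\item[\textup{(b)}] some $A\subset\bdy X$ with $0<\nu(A)<1$ has finite
perimeter\/\textup{;}
\item[\textup{(c)}] $B_p(\bdy X)$ contains a nonconstant function.
\end{enumerate}
\end{cor}

For Cayley graphs, Stallings' theorem~\cite{St} says that (a) holds exactly when
the group splits over a finite subgroup.

\begin{proof}
Let $U\subset X$ have finite edge boundary. By Proposition~\ref{prop-kernel},
$\Tr\one_U=0$ if and only if $U$ is finite, and $\Tr\one_U=1$ if and only if
$X\setminus U$ is finite. Together with the above description of the sets of
finite perimeter, this shows that (a) and (b) are equivalent. Clearly (b)
implies~(c).

If (c) holds, then truncation gives a bounded nonconstant $f\in B_p(\bdy X)$.
Since $p\le1$, it also belongs to $B_1(\bdy X)$. By Fubini's theorem,
\[
 \B_1(f)=2\int_\R\Theta(\{f>t\}\times\{f\le t\})\,dt ,
\]
so $\{f>t\}$ has finite perimeter for a.e.\ $t$. As $0<\nu(f>t)<1$ for all $t$ in
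some interval, (b) follows.
\end{proof}

\section{Traces of Sobolev functions on domains with a Hardy inequality}
\label{sect-domains}

\emph{In this section $1\le p<\infty$, and $\Om\subsetneq\R^N$, $N\ge2$, is a
domain such that, with $\delta(x)=\dist(x,\bdy\Om)$,}
\begin{equation}\label{eq-H}
 \int_\Om\frac{|u|^p}{\delta^p}\,dx\le C_H\int_\Om|\nabla u|^p\,dx
 \quad\text{\emph{for all} }u\in C_0^\infty(\Om).
\end{equation}
\emph{The comparison constants depend only on $N$, $p$ and $C_H$.}

\medskip

By Lewis~\cite{Le}, inequality \eqref{eq-H} holds for $p>1$ whenever the
complement of $\Om$ is uniformly $p$-fat. This is so for every $\Om$ if $p>N$,
and for every simply connected planar domain if $p>1$.

Let $L^{1,p}(\Om)$ be the space of locally integrable $u$ with
$\nabla u\in L^p(\Om)$. Let $L_0^{1,p}(\Om)$ consist of those $u$ for which there
are $u_j\in C_0^\infty(\Om)$ with $u_j\to u$ in $L^p_{\rm loc}(\Om)$ and
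$\nabla u_j\to\nabla u$ in $L^p(\Om)$.

Let $X$ be the set of closed cubes in a Whitney decomposition of $\Om$, see
Stein~\cite[Chapter~VI]{Stein}, and let $l(I)$ be the side length of $I\in X$.
We write $I\sim J$ if $I$ and $J$ are distinct and intersect, in which case
$l(I)\le4l(J)$. We make $X$ into a network by setting
\[
 c(I,J)=l(I)^{N-p}+l(J)^{N-p}\quad\text{if }I\sim J,
\]
and $c(I,J)=0$ otherwise. Then $m(I)\simeq l(I)^{N-p}$. For $u\in L^{1,p}(\Om)$,
let $Su(I)$ be the mean value of $u$ over $I$.

\begin{thm}\label{thm-domain}
The network $X$ is nonamenable. The operator $u\mapsto\Tr Su$ maps
$L^{1,p}(\Om)$ onto $B_p(\bdy X)$, its kernel is $L_0^{1,p}(\Om)$, and
\[
 \inf_{\Tr Su=f}\int_\Om|\nabla u|^p\,dx\simeq
 \int_{\bdy X}\int_{\bdy X}|f(\xi)-f(\eta)|^p\,\theta(\xi,\eta)\,
 d\nu(\xi)\,d\nu(\eta).
\]
If $p>1$, then this operator has a bounded linear right inverse.
\end{thm}

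\begin{remark}
If $\Om$ is bounded, then the coordinate functions belong to $L^{1,p}(\Om)$.
Hence the cubes visited by the walk converge a.s.\ to a point
$\pi(\om_\infty)$, which lies on $\bdy\Om$ by transience. For
$u\in L^{1,p}(\Om)\cap C(\overline\Om)$ we get $\Tr Su=u\circ\pi$, so this notion
of trace extends the usual one. In general $\bdy X$ is finer than $\bdy\Om$, as it
must be, for instance, when $\Om$ is a slit disc.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm-domain}]
The concentric cubes $I^*=\frac98I$ lie in $\Om$ and have bounded overlap, and
$I^*$ meets a cube $J\ne I$ only if $J\sim I$. Let $\{\varphi_I\}$ be a smooth
partition of unity with $\varphi_I$ supported in $I^*$ and
$|\nabla\varphi_I|\lesssim1/l(I)$. Note that $\varphi_I=1$ on $\frac12I$.
For $v:X\to\R$ put $Tv=\sum_Iv(I)\varphi_I$. On $I$ we have
\begin{equation}\label{eq-T}
 |Tv-v(I)|+l(I)|\nabla Tv|\lesssim\sum_{J\sim I}|v(J)-v(I)|.
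\end{equation}
If $I\sim J$, then $I^*\cap J^*$ contains a cube of comparable size. The
Poincar\'e inequality on $I^*$ and on $J^*$ thus gives
\[
 c(I,J)|Su(I)-Su(J)|^p\lesssim\int_{I^*\cup J^*}|\nabla u|^p\,dx .
\]
Summing these estimates, we obtain
\begin{equation}\label{eq-ST}
 \E_p(Su)\lesssim\int_\Om|\nabla u|^p\,dx\quad\text{and}\quad
 \int_\Om|\nabla Tv|^p\,dx\lesssim\E_p(v).
\end{equation}
For finite $A\subset X$, we apply \eqref{eq-H} to $T\one_A$ and get
\[
 m(A)\lesssim\int_\Om\frac{|T\one_A|^p}{\delta^p}\,dx\lesssim\E_p(\one_A)
 =2c\bigl(A\times(X\setminus A)\bigr).
\]
So \eqref{eq-cheeger} holds, and $X$ is nonamenable with $\rho$ bounded away from
$1$ in terms of $N$, $p$ and $C_H$.

If $v\in D_p(X)$, then $STv-v\in\ell^p(m)$ by \eqref{eq-T}, and hence
$\Tr STv=\Tr v$. The surjectivity and the two-sided estimate now follow from
\eqref{eq-ST} and Theorem~\ref{thm-main}. For $p>1$,
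Proposition~\ref{prop-linear} shows that $TH$ is a bounded linear right inverse.

It remains to find the kernel. The Poincar\'e inequality gives
\[
 \sum_{I\in X}\int_I\frac{|u-Su(I)|^p}{\delta^p}\,dx
 \lesssim\int_\Om|\nabla u|^p\,dx .
\]
Therefore $u/\delta\in L^p(\Om)$ if and only if $Su\in\ell^p(m)$, which by
Proposition~\ref{prop-kernel} means that $\Tr Su=0$. If $u\in L_0^{1,p}(\Om)$,
then $u/\delta\in L^p(\Om)$ by \eqref{eq-H} and Fatou's lemma. Conversely, assume
that $u\in L^{1,p}(\Om)$ and $u/\delta\in L^p(\Om)$. Let $A_j$ be finite sets
increasing to $X$, and put $\chi_j=T\one_{A_j}$. Then
$|\nabla\chi_j|\lesssim1/\delta$, and on each compact subset of $\Om$ we have
$\chi_j=1$ for large $j$. By dominated convergence,
$\nabla(\chi_ju)\to\nabla u$ in $L^p(\Om)$. Mollifying $\chi_ju$ shows that
$u\in L_0^{1,p}(\Om)$.
\end{proof}

\end{document}
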